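\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
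\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}

\title{Large deviations of random band matrices at the edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N\times N$ real symmetric or complex Hermitian Gaussian matrices with independent entries, a bounded diagonal mean, and an arbitrary variance profile with bounded row sums. Let $K^{-1}$ be the largest variance. For $K\gg\log N\log\log N$, we determine the upper tail of the largest eigenvalue to leading exponential order by an explicit variational formula. No mean-field, regularity or irreducibility assumption is made.

For band matrices of width $W\ll L$ on $(\Z/L\Z)^d$, in any dimension, we obtain a large deviation principle at speed $W^d$ under the optimal condition $W^d\gg\log N$. We also identify the limit of the largest eigenvalue at the critical width $W^d\asymp\log N$. The rate function vanishes like $(x-2)^{(6-d)/4}$ at the edge when $d\le5$, and it jumps at the edge when $d\ge6$. Consequently, critical band matrices always have outliers in dimensions $d\le5$, while for $d\ge6$ outliers appear only above a positive threshold of $\log N/W^d$.
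\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{random band matrix} (RBM) is a self-adjoint random matrix indexed by a torus with $N=L^d$ sites, whose entries vanish between sites at distance larger than a band width $W$. With the usual normalization, its eigenvalue distribution converges to the semicircle law on $[-2,2]$. Much is now known about the typical behavior of RBMs. Delocalization has been proved in the bulk \cite{YY,DYYY2,DYYY3,LY}, and Yang and Yin \cite{YaYi} extended it to the spectral edge for $d\in\{1,2\}$. The edge eigenvalue statistics were studied in \cite{Sod,LZ}.

This paper concerns two questions about atypical behavior. First, what is the probability that the largest eigenvalue exceeds a given $x>2$? Second, where is the largest eigenvalue when $W^d\asymp\log N$? At this width the volume is so large that rare local fluctuations do occur somewhere, so the second question depends on the first. In the Gaussian case, the norm tends to $2$ if $W^d\gg\log N$ and diverges if $W^d\ll\log N$, and in between it is known up to a constant factor \cite{BvH,LvHY}. See \cite{ASTY} for criteria for the presence of outliers. The critical regime has been solved for Erd\H{o}s--R\'enyi graphs \cite{ADK,TY}, where each outlier is produced by one vertex of large degree. That analysis relies on the graph being locally a tree, which the graph of an RBM is not.

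The large deviations of the largest eigenvalue were computed for the GOE in \cite{BDG}. Guionnet and Husson \cite{GH} introduced a method based on spherical integrals. It has been applied to sub-Gaussian and deformed Wigner matrices \cite{CDG,McK}, and recently large deviations were obtained for polynomials in Gaussian matrices \cite{GHR}. The works closest to ours are those of Husson \cite{Hus} and of Ducatez, Guionnet and Husson \cite{DGH}. They treat variances of order $1/N$ with a macroscopic limiting profile, which for RBMs forces $W\asymp L$. Randomly diluted Wigner matrices were treated in \cite{AB}. For general deterministic profiles there are tail inequalities \cite{BvH,BBvH,BrvH,BKNPW}, but these do not identify the exponential rate of a given profile. To our knowledge, both questions were open for RBMs with $W\ll L$ in every dimension.

We answer both questions for Gaussian matrices. The first is answered for \emph{every} variance profile.

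\subsection{The model and overview of main results}

Let $\F=\R$ if $\beta=1$ and $\F=\mathbb C$ if $\beta=2$.

\begin{definition}[General model]\label{def:model}
Fix $C_0\ge1$. Let $a\in\R^N$, and let $S\neq0$ be a symmetric $N\times N$ matrix with nonnegative entries, such that $|a_i|\le C_0$ and $\sum_jS_{ij}\le C_0$ for all $i$. We set
\[
H=\diag(a)+X,\qquad K:=\big(\max_{i,j}S_{ij}\big)^{-1}.
\]
Here $X$ is self-adjoint over $\F$, and its entries are independent centered Gaussians up to symmetry. They satisfy $\E|X_{ij}|^2=S_{ij}$ for $i\ne j$ and $\E X_{ii}^2=\frac2\beta S_{ii}$. For $\beta=2$, the off-diagonal entries are rotation invariant.
\end{definition}

\begin{definition}[Random band matrices]\label{def:band}
Let $f$ be an even probability density on $\R^d$ supported in $[-1,1]^d$. We assume that $f$ is continuous or is the uniform density on a convex body. The RBM of integer width $W$ is the matrix of Definition~\ref{def:model} with index set $(\Z/L\Z)^d$, $a=0$, and
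\[
S_{ij}=W^{-d}f\big((i-j)/W\big),
\]
where $i-j$ is represented in $(-L/2,L/2]^d$.
\end{definition}

Our results, stated precisely in Section~\ref{sec:main}, are as follows.
\begin{itemize}
\item {\bf Upper tail for an arbitrary profile} (Theorem~\ref{thm:general}). We compute $\log\P(\lmax(H)\ge x)$ up to a factor $1+\oo(1)$ when $K\gg\log N\log\log N$.
\item {\bf Large deviations and critical width} (Theorem~\ref{thm:band}). For RBMs, we prove a large deviation principle when $W^d\gg\log N$, and we find the limit of $\lmax(H)$ when $W^d\asymp\log N$.
\item {\bf Critical dimension six} (Theorem~\ref{thm:edge} and Corollary~\ref{cor:outlier}). We determine the order of the rate function at the edge, and deduce that there is an outlier transition at critical width exactly when $d\ge6$.
\end{itemize}
We treat only Gaussian entries, since large deviations depend on the entry law already for Wigner matrices \cite{CDG}.

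\subsection{Difficulties and new ideas}

The method of spherical integrals compares two free energies of order $N$. Here the answer is of order $K$, which may be almost as small as $\log N$. Estimating the two free energies separately is therefore too crude, and their extensive parts must cancel exactly. A second difficulty is the lack of stability. The rare event is governed by an \emph{unstable} real solution of the Dyson equation, and for a general profile the stability operator has no useful spectral gap.

For the upper bound we take up the key idea of \cite{YaYi}. There, the instability at the edge is bypassed by following the resolvent of a matrix Brownian motion along characteristic lines, and by bounding the drift with Ward's identity. That argument builds on \cite{vSW,YY}. We follow \emph{two} characteristics that end at the same point, and we choose them at each time by minimizing a potential. The extensive terms of the two resolvents cancel in the drift of this potential. Minimality gives an inequality, \eqref{eq:ward}, which takes the place of Ward's identity on the real axis and controls all error terms. No stability operator is inverted.

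Our potential is a deformation of Lehner's variational formula for the edge \cite{Leh}. A different deformation appears in \cite{BKNPW}. Potentials of partly free models are also followed along small increments in \cite{WLZ} and in work on matrix discrepancy.

For the lower bound we attach to $H$ a Gaussian vector whose covariance is the resolvent, and we transport the pair by an explicit map. This is a version of the tilt of \cite{GH} in which only ratios of densities appear. As in \cite{CDG,DGH}, the tilt is increased until the largest eigenvalue reaches its target. The inf--sup form \eqref{eq:dual} of our rate function has the same structure as the formula in \cite{DGH}.

\subsection*{Organization of the remaining text}
Section~\ref{sec:main} contains the main results and Section~\ref{sec:tools} the deterministic tools. The upper and lower bounds are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}. Section~\ref{sec:band} treats band matrices.

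The letters $c,C$ denote positive constants that do not depend on $N$, $K$ or $W$. For self-adjoint matrices, $\preceq$ is the order of quadratic forms. We write $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\tr}$ for the operator, Hilbert--Schmidt and trace norms, and $\circ$ for the entrywise product. For a vector $\xi$, $|\xi|^2$ is the vector $(|\xi_i|^2)_i$.

\section{Main results}\label{sec:main}

Let $\cP$ be the set of probability vectors in $\R^N$. For $p\in\cP$ and $v\ge0$, define
\[
y_i(p):=\sqrt{p_i(Sp)_i},\qquad \Phi(v):=\int_2^{2+v}\sqrt{t^2-4}\,\dd t .
\]

\begin{definition}[Rate function]
For $x\in\R$, let
\begin{equation}\label{eq:primal}
I(x):=\inf\Big\{\sum_i\Phi(v_i):\ p\in\cP,\ v\in[0,\infty)^N,\ \ip ap+\sum_i(2+v_i)y_i(p)\ge x\Big\}.
\end{equation}
We also set $\lambda_+:=\max_{p\in\cP}\big\{\ip ap+2\sum_iy_i(p)\big\}$.
\end{definition}

The number $\lambda_+$ is the dual form of Lehner's formula for the right edge of the deterministic spectrum. In \eqref{eq:primal}, each site may raise its own edge from $2$ to $2+v_i$, at the price given by the GUE rate function $\Phi$.

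\begin{theorem}[Upper tail]\label{thm:general}
In the setting of Definition~\ref{def:model}, for every $\e\in(0,1)$ there is $C=C(\e,C_0)$ with the following property. If $K\ge C$ and $K/\log K\ge C\log N$, then for all $x\in[\lambda_++\e,C_0]$,
\[
\exp\Big(-(1+\e)\frac\beta2I(x)\Big)\le\P\big(\lmax(H)\ge x\big)\le\exp\Big(-(1-\e)\frac\beta2I(x)\Big).
\]
The lower bound requires only $K\ge C$.
\end{theorem}

Theorem~\ref{thm:band} shows that the upper bound fails when $K\asymp\log N$. Thus the condition on $K$ is optimal up to a factor $\log\log N$. Bipartite profiles give the largest singular value of rectangular matrices.

\begin{example}
If $a=0$ and $S_{ij}=1/N$, the uniform vector $p$ is optimal and $I(x)=N\Phi(x-2)$. This is the result of \cite{BDG}. If $a=0$ and $KS$ is the adjacency matrix of a star with $K$ leaves, then $K^{-1}I(x)\to x^2-1-2\log x$ for $x>1$, which is the tail exponent of a $\chi$-distribution.
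\end{example}

For RBMs, the rate function has the continuum limit
\begin{equation}\label{eq:cont}
\cI(x):=\inf\Big\{\int_{\R^d}\Phi(v):\ p,v\ge0,\ \int_{\R^d}p=1,\ \int_{\R^d}(2+v)\sqrt{p\,(f*p)}\ge x\Big\}.
\end{equation}

\begin{theorem}[Random band matrices]\label{thm:band}
In the setting of Definition~\ref{def:band}, suppose that $W\to\infty$, $L/W\to\infty$ and $W^{-d}\log N\to b\in[0,\infty)$. Then
\begin{equation}\label{eq:bandtail}
\lim W^{-d}\log\P\big(\lmax(H)\ge x\big)=-\Big(\frac\beta2\cI(x)-b\Big)_+\qquad\text{for all } x>2.
\end{equation}
Moreover, $\lmax(H)$ and $\|H\|$ converge in probability to
\[
x_b:=\inf\Big\{x>2:\ \frac\beta2\cI(x)>b\Big\}.
\]
If $b=0$, then $\lmax(H)$ satisfies a large deviation principle at speed $W^d$. Its good rate function equals $\frac\beta2\cI$ on $(2,\infty)$, $0$ at $2$, and $+\infty$ on $(-\infty,2)$.
\end{theorem}

\begin{theorem}[The rate function at the edge]\label{thm:edge}
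The function $\cI$ is finite, continuous, strictly increasing and unbounded on $(2,\infty)$. Uniformly in $\kappa\in(0,1]$,
\[
\cI(2+\kappa)\asymp\begin{cases}\kappa^{(6-d)/4},& d\le5,\\ 1,& d\ge6.\end{cases}
\]
\end{theorem}

For $d=1$ and $d=2$, the exponent $W^d\cI(2+\kappa)$ is of order one at $\kappa=W^{-4/5}$ and $\kappa=W^{-2}$, respectively. These are the edge scales that appear in \cite{Sod,YaYi}. The last two theorems immediately give the following.

\begin{corollary}[Outlier transition]\label{cor:outlier}
If $d\le5$, then $x_b>2$ for every $b>0$, and $x_b-2\asymp b^{4/(6-d)}$ as $b\downarrow0$. If $d\ge6$, then $b_*:=\frac\beta2\lim_{x\downarrow2}\cI(x)$ is positive, and $x_b>2$ if and only if $b>b_*$.
\end{corollary}

\section{Main tools}\label{sec:tools}

\subsection{The rate function}

Write $q(p):=\ip p{Sp}$ for any $p\in\R^N$. For $p\in\cP$ we have $q(p)=\sum_iy_i(p)^2\le1/K$. Define
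\[
\Gamma(y):=\int_0^y\sqrt{t^2+4}\,\dd t,\qquad F(y):=\Gamma(y)-\frac{y^2}2,\qquad
\ell_x(\theta,p):=\theta\big(x-\ip ap\big)-\sum_i\Gamma\big(\theta y_i(p)\big).
\]
The function $\Gamma$ is convex. The function $F$ is concave, with $F(0)=0$ and $0\le F'\le2$. For $\rho,\zeta\ge0$,
\begin{equation}\label{eq:F}
F(\sqrt{\rho\zeta})=\inf_{m,z>0}\big\{\rho z+\zeta m+zm-\log(zm)-1\big\}=\inf_{m>0}\big\{\zeta m+\log(1+\rho/m)\big\}.
\end{equation}
Indeed, put $y=\sqrt{\rho\zeta}$ and fix $zm=r^2$. The middle expression becomes $\inf_r\{2yr+r^2-1-2\log r\}$. This vanishes at $y=0$, and its derivative in $y$ is $2r=\sqrt{y^2+4}-y$. The last expression results from minimizing over $z$ first.

\begin{lemma}\label{lem:rate}
We have
\begin{equation}\label{eq:dual}
I(x)=\inf_{p\in\cP}\sup_{\theta\ge0}\ell_x(\theta,p).
\end{equation}
Furthermore, for all $x\in\R$, $\kappa>0$ and $t\ge1$,
\begin{equation}\label{eq:Ibounds}
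\frac K2(x-\lambda_+)_+^2\le I(x)\le K(x+C_0)_+^2,\qquad I(\lambda_++t\kappa)\le t^2I(\lambda_++\kappa).
\end{equation}
\end{lemma}

\begin{proof}
Young's inequality gives $(2+v)y\le\Gamma(y)+\Phi(v)$, with equality when $2+v=\sqrt{y^2+4}$. Hence $\ell_x(\theta,p)\le\sum_i\Phi(v_i)$ for every pair $(p,v)$ admissible in \eqref{eq:primal}. For fixed $p$, equality holds if $2+v_i=(\theta^2y_i^2+4)^{1/2}$ and $\theta$ is chosen to saturate the constraint. Such a $\theta$ exists except in two cases. If $v=0$ is admissible, the infimum over $v$ and the supremum over $\theta$ both vanish. If $v=0$ is not admissible and $y=0$, both are infinite. This proves \eqref{eq:dual}.

The lower bound on $I$ follows from $\Gamma(y)\le2y+y^2/2$ and $q(p)\le1/K$. For the upper bound, take $i,j$ with $S_{ij}=1/K$ and $p=(e_i+e_j)/2$. Then $q(p)\ge1/(2K)$, and we use $\Gamma(y)\ge y^2/2$. Finally, if $(p,v)$ is admissible for $\lambda_++\kappa$, then $\sum_iv_iy_i\ge\kappa$. So $(p,tv)$ is admissible for $\lambda_++t\kappa$, and $\Phi(tv)\le t^2\Phi(v)$.
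\end{proof}

Given $\e\in(0,1)$, we set $C_1:=(2C_0+3)^2$ and $\Theta:=(C_1+2)/\e$. By \eqref{eq:Ibounds}, $I(x)\le C_1K$ for $x\le C_0+3$.

\subsection{The covariance operator}

Write $X=\sum_\alpha g_\alpha A_\alpha$, with independent standard real Gaussians $g_\alpha$, one for each real degree of freedom of $X$. The self-adjoint matrices $A_\alpha$ are orthogonal and satisfy $\|A_\alpha\|_{\HS}^2\le2/K$. Therefore
\begin{equation}\label{eq:bessel}
\sum_\alpha|\tr A_\alpha Y|^2\le\frac2K\|Y\|_{\HS}^2,\qquad\Big\|\sum_\alpha c_\alpha A_\alpha\Big\|_{\HS}^2\le\frac2K\sum_\alpha|c_\alpha|^2
\end{equation}
for every complex matrix $Y$ and all complex $c_\alpha$. Let $\cS[B]:=\sum_\alpha A_\alpha BA_\alpha$. This map preserves positivity and is self-adjoint with respect to the trace. If $B$ is self-adjoint over $\F$ with diagonal $b$, then
\begin{equation}\label{eq:S}
\cS[B]=\diag(Sb)+\mathbf 1_{\beta=1}\,S\circ B,\qquad\sum_\alpha(\tr A_\alpha B)^2=\frac2\beta\|B\|_S^2,\qquad\|\cS[B]\|\le\frac2K\|B\|_{\tr},
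\end{equation}
where $\|B\|_S^2:=\sum_{i,j}S_{ij}|B_{ij}|^2$. The first two identities are direct computations. The third bound follows from \eqref{eq:bessel} for rank-one $B$, and then in general by the triangle inequality. We abbreviate $q(B):=q(b)$.

The next estimate is of the same type as the crossing bounds of \cite{BBvH}.

\begin{lemma}\label{lem:cross}
Let $M$ be self-adjoint, let $P$ be an orthogonal projection, and put $B_\alpha:=A_\alpha-PA_\alpha P$. Then
\[
\sum_\alpha\cS[MB_\alpha M]^2\preceq\frac4{K^2}\|M\|^2\,\cS[M^2].
\]
\end{lemma}

\begin{proof}
Fix a vector $u$ and set $Y_k:=\sum_\mu MA_\mu ue_k^*A_\mu M$. The $k$-th coordinate of $\cS[MB_\alpha M]u$ is $\tr B_\alpha Y_k=\tr A_\alpha(Y_k-PY_kP)$. Applying both inequalities in \eqref{eq:bessel}, we get
\[
\sum_\alpha\big\|\cS[MB_\alpha M]u\big\|^2\le\frac2K\sum_k\|Y_k\|_{\HS}^2
=\frac2K\sum_j\Big\|\sum_\mu(MA_\mu u)_jA_\mu M\Big\|_{\HS}^2\le\frac4{K^2}\|M\|^2\sum_\mu\|MA_\mu u\|^2 .
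\]
The last sum equals $\ip u{\cS[M^2]u}$.
\end{proof}

\subsection{Classes of eigenvector profiles}

The form $q$ need not be convex or concave. We therefore split $\cP$ into convex pieces on which it is almost constant, using Maurey's sampling argument. A \emph{class} is a compact convex subset of $\cP$ that contains a vector with strictly positive entries. For a class $\cC$, let $q_\cC:=\max_{p\in\cC}q(p)$.

\begin{lemma}\label{lem:net}
Let $\delta\in(0,1)$ and $K\ge2$. Then $\cP$ is covered by at most $N^{C\log K}$ classes $\cC$, with $C=C(\delta,C_0)$, on each of which $q\ge q_\cC-4\delta/K$.
\end{lemma}

\begin{proof}
Given $p\in\cP$, let $\hat p$ be the empirical measure of $n\ge1/\delta$ independent samples from $p$. Then $K(S\hat p)_i$ is an average of $n$ independent $[0,1]$-valued variables with mean $\mu_i:=K(Sp)_i$, and $\sum_i\mu_i\le C_0K$. Let $\pi_i$ be the probability that this average deviates from $\mu_i$ by more than $\delta$.

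At most $8C_0K/\delta$ indices have $\mu_i\ge\delta/8$. For these, Hoeffding's inequality gives $\pi_i\le2e^{-2n\delta^2}$. For the others, Chernoff's bound gives $\pi_i\le(e\mu_i/\delta)^{n\delta}\le(e\mu_i/\delta)(e/8)^{n\delta-1}$. Hence $\sum_i\pi_i<1$ for some $n\le C\log K$ that does not depend on $p$.

It follows that the sets $\{p\in\cP:\|S(p-\hat p)\|_\infty\le\delta/K\}$, indexed by the at most $N^n$ possible $\hat p$, cover $\cP$. Each contains the mixture of $\hat p$ with the uniform vector taken with weight $\delta$, so it is a class. On it, $|q(p)-q(\hat p)|=|\ip{p+\hat p}{S(p-\hat p)}|\le2\delta/K$.
\end{proof}

\section{The flow and the upper bound}\label{sec:upper}

This section proves the following estimate.

\begin{proposition}\label{prop:upper}
Let $\e\in(0,1)$ and $|x|\le C_0$. If $K\ge C$ and $K/\log K\ge C\log N$ for a large enough $C=C(\e,C_0)$, then
\[
\P(\lmax(H)\ge x)\le\exp\Big(-\frac\beta2I(x-\e)+\e K\Big).
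\]
\end{proposition}

All matrices in this section are self-adjoint over $\F$. For a class $\cC$, let $\widehat\cC$ be the set of matrices $\psi\succeq0$ whose diagonal lies in $\cC$, and put $\lambda_\cC(Y):=\max_{\psi\in\widehat\cC}\tr Y\psi$. The main step is a bound on exponential moments.

\begin{lemma}\label{lem:mgf}
For every class $\cC$, every $\theta\ge0$ and every $\delta\in(0,1)$,
\[
\frac2\beta\log\E e^{\frac\beta2\theta\lambda_\cC(H)}\le\max_{p\in\cC}\Big\{\theta\ip ap+\sum_iF(\theta y_i(p))\Big\}+\frac{\theta^2}2q_\cC+\frac{20\delta\theta^2}K+\frac{11\theta}{\delta^2\sqrt K}+\frac{\log N}{\delta^3}+1 .
\]
\end{lemma}

\begin{proof}[\bf Proof of Proposition~\ref{prop:upper}]
Let $\cC$ be one of the classes in Lemma~\ref{lem:net}, and define
\[
\varphi(\theta,p):=\theta\big(x-\ip ap\big)-\sum_iF(\theta y_i(p))-\frac{\theta^2}2q_\cC=\ell_x(\theta,p)-\frac{\theta^2}2\big(q_\cC-q(p)\big).
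\]
The first expression is convex in $p$, because \eqref{eq:F} writes $F(\theta y_i(p))$ as an infimum of affine functions of $p$. The second is concave in $\theta$. By the minimax theorem,
\[
\max_{0\le\theta\le\Theta K}\min_{p\in\cC}\varphi(\theta,p)\ge\min_{p\in\cC}\max_{0\le\theta\le\Theta K}\ell_x(\theta,p)-2\delta\Theta^2K .
\]
For each $p$, the inner maximum on the right is at least $I(x-\e)$. Indeed, if $\ell_{x-\e}(\Theta K,p)\ge0$, then $\ell_x(\Theta K,p)\ge\e\Theta K\ge I(x-\e)$. Otherwise the concave function $\ell_{x-\e}(\cdot,p)$ attains its supremum on $[0,\Theta K]$, and we use \eqref{eq:dual}. Markov's inequality and Lemma~\ref{lem:mgf} now give
\[
\frac2\beta\log\P(\lambda_\cC(H)\ge x)\le-I(x-\e)+22\delta\Theta^2K+11\Theta\delta^{-2}\sqrt K+\delta^{-3}\log N+1 .
\]
If $u$ is a unit top eigenvector of $H$, then $|u|^2$ belongs to some class $\cC$, and $\lambda_\cC(H)=\lmax(H)$. We choose $\delta=\e/(44\Theta^2)$ and take a union bound over the $N^{C\log K}$ classes.
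\end{proof}

\subsection{Two characteristics}

Fix $\cC$, $\theta>0$ and $\delta$, and put $\gamma:=\delta^{-3}$. We smooth $\theta\lambda_\cC$ by the von Neumann entropy:
\[
h(Y):=\max_{\psi\in\widehat\cC}\big\{\theta\tr Y\psi-\gamma\tr\psi\log\psi\big\},\qquad 0\le h(Y)-\theta\lambda_\cC(Y)\le\gamma\log N .
\]

\begin{lemma}\label{lem:h}
The maximizer $\psi$ in $h(Y)$ is positive definite. As $\Xi\to0$,
\[
0\le h(Y+\Xi)-h(Y)-\theta\tr\psi\Xi\le\frac{\theta^2}{2\gamma}\tr\psi\Xi^2+\OO(\|\Xi\|^3).
\]
\end{lemma}

\begin{proof}
At a singular matrix, the entropy has infinite slope in the direction of a positive definite element of $\widehat\cC$. Hence $\psi\succ0$. The lower bound follows by using $\psi$ as a competitor for $h(Y+\Xi)$.

For the upper bound, optimality gives $\tr(\theta Y-\gamma\log\psi)\psi'\le h(Y)$ for all $\psi'\in\widehat\cC$. By the Gibbs variational principle and the Golden--Thompson inequality,
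\[
h(Y+\Xi)-h(Y)\le\max_{\psi'\in\widehat\cC}\tr\psi'\big(\theta\Xi+\gamma\log\psi-\gamma\log\psi'\big)\le\gamma\log\tr e^{\log\psi+\theta\Xi/\gamma}\le\gamma\log\tr\psi e^{\theta\Xi/\gamma}.
\]
It remains to expand the exponential and use $\log(1+t)\le t$.
\end{proof}

Think of $Y$ as the present value of a matrix Brownian motion with variance profile $S$, and of $\tau$ as the time that remains. Let $\cR[B]:=\cS[B]+B/K$.

\begin{definition}[Potential]
For $\tau>0$ and $M,Z\succ0$, let
\[
\cU(\tau,Y;M,Z):=h\big(Y+Z+\tau\cR[M]\big)+\tr ZM-\log\det(ZM)-N .
\]
\end{definition}

The last three terms have a nonnegative sum, and $h$ is monotone. Therefore
\begin{equation}\label{eq:Ulower}
\cU(\tau,Y;M,Z)\ge\theta\lambda_\cC(Y).
\end{equation}

\begin{lemma}[Ward inequality]\label{lem:ward}
Suppose that $(M,Z)$ minimizes $\cU(\tau,Y;\cdot,\cdot)$, and let $\psi$ be the maximizer in $h(Y+Z+\tau\cR[M])$. Then
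\begin{gather}
Z^{-1}=M+\theta\psi,\qquad M^{-1}=Z+\theta\tau\cR[\psi],\label{eq:crit}\\
\tau M\cR[\psi]M\preceq\psi .\label{eq:ward}
\end{gather}
In particular,
\begin{equation}\label{eq:ward2}
\tau M\psi M\preceq K\psi,\qquad\tau\|M\|^2\le K,\qquad\tau\tr\psi\,\cS[M^2]\le1 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:h}, $h$ is differentiable with gradient $\theta\psi$. The equations \eqref{eq:crit} state that the derivatives of $\cU$ in $Z$ and $M$ vanish. They give
\[
\theta\tau\cR[\psi]=M^{-1}-(M+\theta\psi)^{-1}\preceq\theta M^{-1}\psi M^{-1},
\]
which is \eqref{eq:ward}. Dropping $\cS[\psi]\succeq0$ gives the first bound in \eqref{eq:ward2}. Testing that bound on a top eigenvector of $M$ gives the second, since $\psi\succ0$. The trace of \eqref{eq:ward} gives the third.
\end{proof}

By \eqref{eq:crit}, $G=M$ and $G=M+\theta\psi$ solve the same Dyson equation $G=(E-\tau\cR[G]-Y)^{-1}$, with $E=Y+M^{-1}+\tau\cR[M]$. They are thus resolvents of $Y$ on two characteristic lines that end at the same matrix $E$.

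\subsection{The drift of the potential}

When $Y$ moves, we keep the two spectral parameters $Y+M^{-1}$ and $Y+Z$ fixed. We make an exception on the few directions where $\psi$ is large, since there the increment is better absorbed by $h$.

\begin{lemma}\label{lem:drift}
In the setting of Lemma~\ref{lem:ward}, for each $\alpha$ there are smooth curves $M_\alpha(s)$, $Z_\alpha(s)$ through $M$, $Z$, and a number $D_\alpha$, such that as $s\to0$,
\begin{equation}\label{eq:expand}
\cU\big(\tau,Y+sA_\alpha;M_\alpha(s),Z_\alpha(s)\big)\le\cU(\tau,Y;M,Z)+s\theta\tr\psi A_\alpha+s^2D_\alpha+\OO(|s|^3).
\end{equation}
Moreover,
\begin{equation}\label{eq:drift}
\sum_\alpha D_\alpha+\frac\beta4\sum_\alpha(\theta\tr\psi A_\alpha)^2\le\theta\tr\psi\cR[M]+\frac{\theta^2}2q_\cC+\frac{20\delta\theta^2}K+\frac{4\theta}{\delta^2\sqrt{K\tau}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $P$ be the spectral projection of $\psi$ onto $(\delta^2,1]$. Put $Q:=1-P$, $\psi_P:=P\psi$ and $\psi_Q:=Q\psi$. Then $P$ has rank at most $\delta^{-2}$, and $\|\psi_Q\|_{\HS}\le\delta$. With $B_\alpha:=A_\alpha-PA_\alpha P$, set
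\[
Z_\alpha(s):=Z-sB_\alpha,\qquad M_\alpha(s):=(M^{-1}-sB_\alpha)^{-1}.
\]
The argument of $h$ changes by
\[
sPA_\alpha P+\tau\cR[M_\alpha(s)-M]=s\Xi_\alpha+\OO(s^2),\qquad\Xi_\alpha:=PA_\alpha P+\tau\cR[MB_\alpha M].
\]
By \eqref{eq:crit}, we have
\[
\tr Z_\alpha(s)M_\alpha(s)-N=\tr(Z-M^{-1})M_\alpha(s)=-\theta\tau\tr\psi\cR[M_\alpha(s)].
\]
The change of this quantity cancels the term $\theta\tau\tr\psi\cR[M_\alpha(s)-M]$ coming from $h$. The change of $-\log\det(ZM)$ is
\[
s\tr(Z^{-1}-M)B_\alpha+\frac{s^2}2\big[\tr(Z^{-1}B_\alpha)^2-\tr(MB_\alpha)^2\big]+\OO(|s|^3).
\]
We insert $Z^{-1}=M+\theta\psi$, so that the extensive term $\tr(MB_\alpha)^2$ cancels. Lemma~\ref{lem:h} then gives \eqref{eq:expand} with
\begin{equation}\label{eq:D}
D_\alpha=\theta\tr\psi B_\alpha MB_\alpha+\frac{\theta^2}2\tr\psi B_\alpha\psi B_\alpha+\frac{\theta^2}{2\gamma}\tr\psi\Xi_\alpha^2 .
\end{equation}
We sum these three terms over $\alpha$ in turn.

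\smallskip\noindent{\bf First term.} We have $B_\alpha Q=A_\alpha Q$ and $B_\alpha P=QA_\alpha P$. For any self-adjoint $T$, the matrix $QTQ-T=-PT-QTP$ has trace norm at most $2\delta^{-2}\|T\|$. Hence \eqref{eq:S} gives
\begin{equation}\label{eq:BTB}
\sum_\alpha\tr\psi B_\alpha TB_\alpha=\tr\psi\,\cS[T]+\tr\psi_P\,\cS[QTQ-T]\le\tr\psi\,\cS[T]+\frac{4\|T\|}{\delta^2K}.
\end{equation}
With $T=M$ and \eqref{eq:ward2}, the first terms in \eqref{eq:D} sum to at most $\theta\tr\psi\cR[M]+4\theta\delta^{-2}(K\tau)^{-1/2}$.

\smallskip\noindent{\bf Second term and the gradient.} In an eigenbasis of $\psi$, one sees that
\[
\sum_\alpha\tr\psi B_\alpha\psi B_\alpha=\tr\psi\,\cS[\psi]-\tr\psi_P\,\cS[\psi_P]=q(\psi)-q(\psi_P)+\mathbf 1_{\beta=1}\big(\|\psi\|_S^2-\|\psi_P\|_S^2\big).
\]
By \eqref{eq:S}, the gradient term in \eqref{eq:drift} equals $\frac{\theta^2}2\|\psi\|_S^2$. Since $\|\cdot\|_S\le K^{-1/2}\|\cdot\|_{\HS}$, we have $\|\psi\|_S^2-\|\psi_P\|_S^2\le2\delta/K$. Since $\psi_P\succeq0$ and $S_{ij}\ge0$, we also have $\|\psi_P\|_S^2\le q(\psi_P)$. The second terms and the gradient term together are therefore at most $\frac{\theta^2}2(q_\cC+4\delta/K)$.

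\smallskip\noindent{\bf Third term.} Write $\Xi_\alpha=PA_\alpha P+\tau\cS[MB_\alpha M]+\frac\tau KMB_\alpha M$. Using \eqref{eq:S}, Lemma~\ref{lem:cross}, \eqref{eq:ward2} and \eqref{eq:BTB}, we get
\begin{align*}
\sum_\alpha\tr\psi(PA_\alpha P)^2&=\tr\psi_P\,\cS[P]\le\frac2{\delta^2K},\\
\tau^2\sum_\alpha\tr\psi\,\cS[MB_\alpha M]^2&\le\frac{4\tau^2}{K^2}\|M\|^2\tr\psi\,\cS[M^2]\le\frac4K,\\
\frac{\tau^2}{K^2}\sum_\alpha\tr(M\psi M)B_\alpha M^2B_\alpha&\le\frac\tau K\sum_\alpha\tr\psi B_\alpha M^2B_\alpha\le\frac{1+4\delta^{-2}}K .
\end{align*}
Thus $\sum_\alpha\tr\psi\Xi_\alpha^2\le33\delta^{-2}/K$, and the third terms sum to at most $17\delta\theta^2/K$. Adding the three bounds proves \eqref{eq:drift}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:mgf}}

Formally, Lemma~\ref{lem:drift} says that $\exp(\frac\beta2\min\cU)$ is a supermartingale along the flow, up to a deterministic factor. We use the maximum principle, so that no regularity of the minimum is needed.

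We may assume $\theta>0$. Fix $\tau_0>0$. For a real vector $w=(w_\alpha)$, put $Y_w:=\diag(a)+\sum_\alpha w_\alpha A_\alpha$. For $\tau\in[\tau_0,1+\tau_0]$, define
\[
\cV(\tau,w):=\frac2\beta\log\E\exp\Big(\frac\beta2\theta\lambda_\cC\big(Y_w+\sqrt{\tau-\tau_0}\,X\big)\Big).
\]
Since $\lambda_\cC$ is Lipschitz, $\cV$ is continuous and $\cV-\theta\lambda_\cC(Y_w)$ is bounded. For $\tau>\tau_0$, $\cV$ is smooth, and the heat equation gives
\begin{equation}\label{eq:HJ}
\partial_\tau\cV=\frac12\sum_\alpha\partial_\alpha^2\cV+\frac\beta4\sum_\alpha(\partial_\alpha\cV)^2 .
\end{equation}
For $\eta>0$, consider
\[
\Psi:=\cU(\tau,Y_w;M,Z)-\cV(\tau,w)+\int_{\tau_0}^\tau k(t)\,\dd t+\eta\sqrt{1+\|w\|^2},\qquad k(t):=\frac{\theta^2}2q_\cC+\frac{20\delta\theta^2}K+\frac{4\theta}{\delta^2\sqrt{Kt}}+1 .
\]

The function $\Psi$ attains its minimum over $(\tau,w,M,Z)$. Indeed, on a sublevel set, $w$ is bounded by \eqref{eq:Ulower}. Testing $h$ with a positive definite element of $\widehat\cC$ and using $\cR[M]\succeq M/K$ then bounds $M$ and $Z$ from above. Finally, the term $-\log\det(ZM)$ keeps them away from singular matrices.

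Suppose that a minimum has $\tau>\tau_0$. Lemmas~\ref{lem:ward} and~\ref{lem:drift} apply at this point. Decreasing $\tau$ shows that $\partial_\tau\cV\ge\theta\tr\psi\cR[M]+k(\tau)$. Moving along the curves in \eqref{eq:expand} shows that
\[
|\partial_\alpha\cV-\theta\tr\psi A_\alpha|\le\eta,\qquad\frac12\partial_\alpha^2\cV\le D_\alpha+\eta .
\]
We insert these bounds into \eqref{eq:HJ} and use \eqref{eq:drift}. The result is $1\le C'(\eta+\eta^2)$, where $C'$ depends only on $N$, $K$ and $\theta$. This is false for small $\eta$.

For small $\eta$, the minimum is therefore at $\tau=\tau_0$, where $\Psi\ge0$ by \eqref{eq:Ulower}. We evaluate $\Psi$ at $\tau=1+\tau_0$ and $w=0$, and let $\eta\to0$. This gives
\[
\frac2\beta\log\E e^{\frac\beta2\theta\lambda_\cC(H)}\le\inf_{M,Z}\cU(1+\tau_0,\diag(a);M,Z)+\frac{\theta^2}2q_\cC+\frac{20\delta\theta^2}K+\frac{8\theta}{\delta^2\sqrt K}+1 .
\]

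It remains to bound the infimum. We restrict it to $M=\diag(m)$ and $Z=\diag(z)$, for which $\cR[M]\preceq\diag(Sm+2m/K)$. The infimum is then at most
\[
\gamma\log N+\inf_{m,z}\max_{p\in\cC}\Big\{\theta\big\langle p,\,a+z+(1+\tau_0)(Sm+2m/K)\big\rangle+\sum_i\big(z_im_i-\log(z_im_i)-1\big)\Big\}.
\]
The expression in braces is affine in $p$ and convex in $(\log m_i,\log z_i)_i$. By Sion's minimax theorem and \eqref{eq:F}, the inf--max equals
\[
\max_{p\in\cC}\Big\{\theta\ip ap+\sum_iF\Big(\theta\sqrt{(1+\tau_0)\big(y_i(p)^2+2p_i^2/K\big)}\Big)\Big\}.
\]
Now let $\tau_0\to0$. Since $0\le F'\le2$, removing the terms $2p_i^2/K$ changes the sum by at most $3\theta/\sqrt K$. This completes the proof. \qed

\section{The lower bound}\label{sec:lower}

The lower bound does not depend on the dimension.

\begin{proposition}\label{prop:lower}
Let $\e\in(0,1)$ and $|x|\le C_0$. There is $C=C(\e,C_0)$ such that for $K\ge C$,
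\[
\P(\lmax(H)\ge x)\ge\exp\Big(-\frac\beta2I(x+3\e)-CK^{3/4}\Big).
\]
\end{proposition}

\subsection{A transport map}

Let $\Omega:=\{\lmax(H)<x\}$. We may assume $\P(\Omega)\ge1/2$, since otherwise there is nothing to prove. Put $z:=x+2\e$ and $G:=(z-H)^{-1}$. By \eqref{eq:dual}, we can fix $p\in\cP$ with $\sup_\theta\ell_{z+\e}(\theta,p)\le I(z+\e)+1$. The choice of $\Theta$ then gives
\begin{equation}\label{eq:pchoice}
\sup_{\theta\ge0}\ell_z(\theta,p)\le I(x+3\e)+1,\qquad\ell_z(\Theta K,p)\le-K .
\end{equation}

On the event $\{H\prec z\}$, sample a centered Gaussian vector $\xi\in\F^N$ with covariance $G$, circularly symmetric if $\beta=2$. Let $\nu$ be the resulting sub-probability law of $(X,\xi)$. The matrix $X$ has a density $\mathsf n(X)\propto\exp(-\frac\beta4\sum|X_{ij}|^2/S_{ij})$ on the span of the $A_\alpha$, where the sum is over $S_{ij}>0$. Completing the square, we find that $\nu$ has a density proportional to
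\begin{equation}\label{eq:density}
\mathsf n\big(X-S\circ\xi\xi^*\big)\det(z-H)^{\beta/2}e^{-\frac\beta2\cE(\xi)}\,\mathbf 1(H\prec z),\qquad\cE(\xi):=\ip{z-a}{|\xi|^2}-\frac12q(|\xi|^2).
\end{equation}

Let $\omega(t):=1/\max(z-t,\e)$ and $m_i:=\E\,\omega(H)_{ii}$. Note that $\omega(H)=G$ on $\Omega$. We have $c\le m_i\le1/\e$, because $\omega(H)_{ii}\ge(\e+\|(z-H)e_i\|)^{-1}$ by Jensen's inequality.

Call a site $i$ \emph{heavy} if $p_i>K^{-1/2}$, and \emph{light} otherwise. For $s\in[0,\sqrt\Theta]$ and $\theta=Ks^2$, define
\[
\phi_i:=\begin{cases}\xi_i\sqrt{1+\theta p_i/m_i},& i\text{ light},\\ \xi_i+\sqrt{\theta p_i},& i\text{ heavy},\end{cases}\qquad X_s:=X+S\circ(\phi\phi^*-\xi\xi^*),\qquad H_s:=\diag(a)+X_s .
\]
The map $T_s:(X,\xi)\mapsto(X_s,\phi)$ is a bijection and preserves the first factor in \eqref{eq:density}. Its Jacobian is $J_s=\prod_{i\text{ light}}(1+\theta p_i/m_i)^{\beta/2}$. There are at most $\sqrt K$ heavy sites, so
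\begin{equation}\label{eq:jac}
\frac2\beta\log J_s\ge\sum_i\log(1+\theta p_i/m_i)-C\sqrt K\log K .
\end{equation}

\begin{lemma}\label{lem:moments}
Let $\|\cdot\|_{L^r}$ be the $L^r$ norm with respect to $\mathbf 1_\Omega\,\nu$. Then, uniformly in $s\in[0,\sqrt\Theta]$,
\begin{gather}
\Big\|\sup_s\|\partial_sH_s\|_{\HS}\Big\|_{L^2}\le C,\qquad\big\|\tr G(H_s-H)\big\|_{L^1}\le C\sqrt K,\label{eq:mom1}\\
\Big\|\cE(\phi)-\cE(\xi)-\theta\ip{z-a-Sm}p+\frac{\theta^2}2q(p)\Big\|_{L^1}\le CK^{3/4}.\label{eq:mom2}
\end{gather}
\end{lemma}

\begin{proof}
On $\Omega$ we have $\|G\|\le1/\e$, so all conditional moments of the $\xi_i$ are bounded. Put $w_i:=C\sqrt{Kp_i}\,(1+|\xi_i|)$. Then $|\partial_s\phi_i|\le w_i$ and $|\phi_i-\xi_i|\le w_i$. Since $S_{ij}^2\le S_{ij}/K$,
\[
\sup_s\|\partial_sH_s\|_{\HS}^2\le\frac4K\sum_{i,j}S_{ij}w_i^2(|\xi_j|+w_j)^2 .
\]
The mean of the right side is at most $C\sum_{i,j}S_{ij}p_i(1+Kp_j)\le C$.

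At both light and heavy sites we also have $|\phi_i-\xi_i|\le CKp_i(1+|\xi_i|)$. We use this bound on the terms of $\phi_i\bar\phi_j-\xi_i\bar\xi_j$ that are linear in $\phi-\xi$, and $w_iw_j\le(w_i^2+w_j^2)/2$ on the quadratic term. It follows that $|\phi_i\bar\phi_j-\xi_i\bar\xi_j|$ has conditional mean at most $CK(p_i+p_j)$. By the Cauchy--Schwarz inequality, $\sum_jS_{ij}|G_{ij}|\le CK^{-1/2}$. This proves \eqref{eq:mom1}.

For \eqref{eq:mom2}, we first note that for deterministic $u\in\R^N$,
\begin{equation}\label{eq:lin}
\big\|\ip u{|\xi|^2-m}\big\|_{L^2}\le C\|u\|_2+CK^{-1/2}\|u\|_1 .
\end{equation}
Indeed, the conditional variance of $\ip u{|\xi|^2}$ is at most $2\|G\|^2\|u\|_2^2$. Moreover, $H\mapsto\omega(H)$ is $\e^{-2}$-Lipschitz in the Hilbert--Schmidt norm, so the Gaussian Poincar\'e inequality gives $\operatorname{Var}\omega(H)_{ii}\le C/K$.

Let $\Delta:=|\phi|^2-|\xi|^2$, so that $\|\Delta_i\|_{L^2}\le CKp_i$. At heavy sites, $\|\Delta_i-\theta p_i\|_{L^2}\le C\sqrt{Kp_i}\le CK^{3/4}p_i$. At light sites, $\Delta_i-\theta p_i=\frac{\theta p_i}{m_i}(|\xi_i|^2-m_i)$ and $p_i^2\le K^{-1/2}p_i$. Hence \eqref{eq:lin} gives
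\begin{equation}\label{eq:lin2}
\big\|\ip u{\Delta-\theta p}\big\|_{L^2}\le CK^{3/4}\|u\|_\infty .
\end{equation}
The random variable in \eqref{eq:mom2} equals
\[
\Big\langle z-a-Sm-\frac\theta2Sp,\ \Delta-\theta p\Big\rangle-\big\langle S(|\xi|^2-m),\Delta\big\rangle-\frac12\big\langle S(\Delta-\theta p),\Delta\big\rangle .
\]
The first term is bounded by \eqref{eq:lin2}. Applying \eqref{eq:lin} and \eqref{eq:lin2} to the rows of $S$, we see that the coordinates of $S(|\xi|^2-m)$ and $S(\Delta-\theta p)$ have $L^2$ norm at most $CK^{-1/4}$. Since $\sum_i\|\Delta_i\|_{L^2}\le CK$, the other two terms are $\OO(K^{3/4})$ in $L^1$.
\end{proof}

\subsection{Proofs of Proposition~\ref{prop:lower} and Theorem~\ref{thm:general}}

\begin{proof}[\bf Proof of Proposition~\ref{prop:lower}]
Let $s_k:=k\sqrt\Theta/n$ for $0\le k\le n$. By Lemma~\ref{lem:moments} and Markov's inequality, we can choose a constant $C_2$, then an integer constant $n\ge C_2\sqrt\Theta/\e$, and then an event $\cG\subset\Omega$ with $\nu(\cG)\ge1/4$, such that on $\cG$:
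\begin{itemize}
\item $\|\partial_sH_s\|_{\HS}\le C_2$ for all $s$;
\item at each $s=s_k$, both $\tr G(H_s-H)$ and the variable in \eqref{eq:mom2} are at most $CK^{3/4}$ in absolute value.
\end{itemize}

Consider a point of $\cG$ and a grid point $s$ with $\lmax(H_s)\le z-\e$. Taylor's formula on the segment from $H$ to $H_s$ gives
\[
\log\frac{\det(z-H_s)}{\det(z-H)}\ge-\tr G(H_s-H)-\frac1{2\e^2}\|H_s-H\|_{\HS}^2\ge-CK^{3/4}.
\]
By \eqref{eq:F}, we also have
\[
-\theta\ip{z-a-Sm}p+\frac{\theta^2}2q(p)+\sum_i\log(1+\theta p_i/m_i)\ge-\ell_z(\theta,p).
\]
We combine these bounds with \eqref{eq:density} and \eqref{eq:jac}. For every measurable $\cG'\subset\cG\cap\{\lmax(H_{s_k})\le z-\e\}$, we obtain
\begin{equation}\label{eq:push}
\nu(T_{s_k}\cG')\ge\exp\Big(-\frac\beta2\ell_z(Ks_k^2,p)-CK^{3/4}\Big)\nu(\cG').
\end{equation}

Let $\cG_k$ be the part of $\cG$ on which $k$ is the first index with $\lmax(H_{s_k})\ge x$. Let $\cG_\infty$ be the part on which there is no such index. We apply \eqref{eq:push} to $\cG_\infty$ with $k=n$. Since $\nu$ has mass at most one, \eqref{eq:pchoice} gives $\nu(\cG_\infty)\le1/8$ for large $K$. Hence $\nu(\cG_k)\ge1/(8n)$ for some $1\le k\le n$.

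Consecutive matrices $H_{s_j}$ differ by at most $\e$ in norm. On $\cG_k$ we therefore have $x\le\lmax(H_{s_k})\le z-\e$. Thus $\P(\lmax(H)\ge x)\ge\nu(T_{s_k}\cG_k)$, and we conclude by \eqref{eq:push} and \eqref{eq:pchoice}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:general}]
Let $x\ge\lambda_++\e$ and $0<\e'<\e$. By \eqref{eq:Ibounds},
\[
I(x)\ge\frac{\e^2K}2,\qquad I(x+3\e')\le\Big(\frac{\e+3\e'}{\e-\e'}\Big)^2I(x-\e').
\]
The theorem follows from Propositions~\ref{prop:upper} and~\ref{prop:lower}, applied with a small enough $\e'$ in place of $\e$.
\end{proof}

\section{Random band matrices}\label{sec:band}

The duality in Lemma~\ref{lem:rate} holds for \eqref{eq:cont} with the same proof, with integrals in place of sums. Here $y:=\sqrt{p\,(f*p)}$ satisfies $\int y\le1$ and $\int y^2\le\|f\|_\infty$. For $t\ge1$ we have $\Gamma(ty)\le t^2\Gamma(y)$ and $\Phi(tv)\le t^2\Phi(v)$. The dual and primal formulas give, respectively,
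\begin{equation}\label{eq:scaling}
\cI(tx)\ge t^2\cI(x),\qquad\cI(2+t\kappa)\le t^2\cI(2+\kappa).
\end{equation}
We will also use that $\Phi(v)\ge\max(v^{3/2},v^2/2)$.

\subsection{Proof of Theorem~\ref{thm:edge}}

By \eqref{eq:scaling} and monotonicity, it suffices to prove the two-sided bound on $\cI(2+\kappa)$. For a probability density $p$, set
\[
g:=f*p,\qquad e:=\sqrt p-\sqrt g,\qquad\mathsf D:=\|e\|_2^2=2-2\int y .
\]
Then $p-g=e^2+2e\sqrt g$ and $y=g+e\sqrt g$. At $x=2+\kappa$, the constraint in \eqref{eq:cont} reads
\begin{equation}\label{eq:constraint}
\int vy\ge\kappa+\mathsf D .
\end{equation}

\smallskip\noindent{\bf Upper bound.} Let $R:=\kappa^{-1/4}$ and $p(u)\propto\exp(-\sqrt{1+|u/R|^2})$. Then $g\ge cp$. Since $f$ is even, Taylor's formula gives $|g-p|\le CR^{-2}p$. Hence $\mathsf D\le\int(g-p)^2/p\le C\kappa$. Therefore $v=C'\kappa\mathbf 1_{|u|\le R}$ satisfies \eqref{eq:constraint} for large $C'$, and
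\[
\cI(2+\kappa)\le C\kappa^{3/2}R^d=C\kappa^{(6-d)/4}.
\]
For $d\ge6$ we use instead that $\cI(2+\kappa)\le\cI(3)<\infty$.

\smallskip\noindent{\bf Lower bound.} Let $\sigma:=(1-d/6)_+$. We claim that for every $p$,
\begin{equation}\label{eq:nash}
\|g\|_3+\|g\|_\infty\le C\kappa^{-\sigma}(\kappa+\mathsf D).
\end{equation}
For any $n\ge1$, we have
\begin{equation}\label{eq:telescope}
g=f^{*(n+1)}*p+\sum_{j=1}^nf^{*j}*\big(e^2+2e\sqrt g\big),\qquad\|e\sqrt g\|_{3/2}\le\mathsf D^{1/2}\|g\|_3^{1/2}.
\end{equation}
The standard bound $\|f^{*j}\|_\infty\le Cj^{-d/2}$ for bounded densities gives $\|f^{*j}\|_3\le Cj^{-d/3}$ and $\|f^{*j}\|_{3/2}\le Cj^{-d/6}$.

If $d\le5$, Young's convolution inequality yields
\[
\|g\|_3\le C\big(n^{-d/3}+n^{2\sigma}\mathsf D+n^\sigma\mathsf D^{1/2}\|g\|_3^{1/2}\big).
\]
Choosing $n=\lceil\kappa^{-1/2}\rceil$ gives the bound on $\|g\|_3$ in \eqref{eq:nash}.

If $d\ge6$, let $\mathsf G:=\sum_{j\ge1}f^{*j}$. The first $n$ terms have total mass $n$, and the rest sum to at most $Cn^{1-d/2}$ pointwise. Hence $\mathsf G$ is bounded and lies in weak $L^{d/(d-2)}$. In particular, it lies in $L^3$ and in weak $L^{3/2}$. Letting $n\to\infty$ in \eqref{eq:telescope} and using the weak Young inequality, we get $\|g\|_3\le C\mathsf D+C\mathsf D^{1/2}\|g\|_3^{1/2}$. Thus $\|g\|_3\le C\mathsf D$.

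In every dimension, $g=f*(g+e^2+2e\sqrt g)$ implies $\|g\|_\infty\le C(\|g\|_3+\mathsf D)$. This proves \eqref{eq:nash}.

Now let $v$ satisfy \eqref{eq:constraint}, and put $J:=\int\Phi(v)$. Then
\[
\kappa+\mathsf D\le\|v\|_{3/2}\|g\|_3+\|v\|_2\|g\|_\infty^{1/2}\mathsf D^{1/2}\le C\big(J^{2/3}\kappa^{-\sigma}+J^{1/2}\kappa^{-\sigma/2}\big)(\kappa+\mathsf D).
\]
It follows that $J\ge c\kappa^{3\sigma/2}$, which is the desired lower bound. \qed

\subsection{Proof of Theorem~\ref{thm:band}}

For a fixed integer $R\ge3$, let $H_\Lambda$ be the restriction of $H$ to a box $\Lambda$ of side $RW$, and let $I_{R,W}$ be its rate function. For this matrix, $K\asymp W^d$ and the dimension is $\OO(K)$. Hence Propositions~\ref{prop:upper} and~\ref{prop:lower} apply to it for large $W$, however large $N$ is.

\begin{lemma}\label{lem:box}
Let $x>2$ and $\e>0$. For all large $R$,
\[
\cI(x)\le\liminf_{W\to\infty}W^{-d}I_{R,W}(x)\le\limsup_{W\to\infty}W^{-d}I_{R,W}(x)\le\cI(x)+\e .
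\]
If $x<2$, then for all large $R$ we have $I_{R,W}(x)=0$ when $W$ is large enough.
\end{lemma}

\begin{proof}
For a symmetric kernel $k\ge0$ on $\R^d$, call $(p,v)$ \emph{$(k,x)$-admissible} if $p$ is a probability density, $v\ge0$, and $\int(2+v)\sqrt{p\,(kp)}\ge x$. Its \emph{cost} is $\int\Phi(v)$. We use three observations.

(i) Let $k_W(u,u'):=f\big((\lfloor Wu\rfloor-\lfloor Wu'\rfloor)/W\big)$. Then $W^{-d}I_{R,W}(x)$ is the infimum of the costs of $(k_W,x)$-admissible pairs with $p$ supported in $[0,R)^d$. Indeed, averaging $p$ over cells of side $1/W$ preserves $k_Wp$ and $\int y^2$. By concavity, it does not decrease $\int F(\theta y)$. The dual formula therefore reduces to \eqref{eq:dual}.

(ii) Suppose that $k\le k'+\delta\mathbf 1(|u-u'|_\infty\le2)$. Then a $(k,x)$-admissible pair of cost $J$ is $(k',x-C\sqrt\delta(1+\sqrt J))$-admissible. This follows from subadditivity of the square root, the Cauchy--Schwarz inequality, and $\|v\|_2^2\le2J$.

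(iii) Let $f_\rho(u,u'):=f(\rho(u-u'))$. By dilation, $(f_1,x)$-admissible pairs correspond to $(f_\rho,\rho^{-d/2}x)$-admissible pairs, and the cost is multiplied by $\rho^{-d}$.

Fix $\delta>0$. Take $\rho=1$ if $f$ is continuous, and $\rho=1-\delta$ otherwise. For large $W$,
\[
k_W\le f_\rho+\delta\mathbf 1(|u-u'|_\infty\le2),\qquad f_{1/\rho}\le k_W+\delta\mathbf 1(|u-u'|_\infty\le2).
\]
The relevant costs are bounded, by \eqref{eq:Ibounds}. The first inequality and (i)--(iii) thus give
\[
W^{-d}I_{R,W}(x)\ge\rho^{-d}\cI\big(\rho^{d/2}(x-C\sqrt\delta)\big).
\]
Letting $\delta\to0$ proves the lower bound, since $\cI$ is continuous.

For the upper bound, there is an $(f_1,x')$-admissible pair with $x'>x$ and cost at most $\cI(x)+\e$. By truncation and monotone convergence, we may assume that $p$ has compact support, after decreasing $x'$ slightly. For small $\delta$, the second inequality and (ii), (iii) turn this pair into a $(k_W,x)$-admissible pair of no larger cost. After a translation, its support lies in $[0,R)^d$ for large $R$, and (i) applies. If $x<2$, the same argument works with $v=0$ and a density for which $\mathsf D<2-x$. Such densities were constructed in the proof of Theorem~\ref{thm:edge}.
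\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:band}]
Let $\pi(x):=\P(\lmax(H_\Lambda)\ge x)$. By Propositions~\ref{prop:upper} and~\ref{prop:lower}, Lemma~\ref{lem:box} and the continuity of $\cI$,
\begin{equation}\label{eq:pi}
\lim_{R\to\infty}\limsup_{W\to\infty}\Big|W^{-d}\log\pi(x)+\frac\beta2\cI(x)\Big|=0\qquad\text{for } x>2.
\end{equation}

\smallskip\noindent{\bf Step 1} (Lower bound). The torus contains $n=\lfloor L/(RW)\rfloor^d$ disjoint boxes, where $n\to\infty$ and $W^{-d}\log n\to b$. Their submatrices are independent, so
\begin{equation}\label{eq:indep}
\P(\lmax(H)<x)\le(1-\pi(x))^n\le e^{-n\pi(x)}.
\end{equation}
Together with \eqref{eq:pi}, this proves the lower bound in \eqref{eq:bandtail}. It also shows that $\P(\lmax(H)\ge x)\to1$ if $x>2$ and $\frac\beta2\cI(x)<b$.

\smallskip\noindent{\bf Step 2} (Upper bound). Let $\chi_{ij}$ be the number of translates of $\Lambda$ that contain both $i$ and $j$, divided by $|\Lambda|$. Summing over all translates, we have
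\[
\ip u{(\chi\circ H)u}=|\Lambda|^{-1}\sum_\Lambda\ip{u_\Lambda}{H_\Lambda u_\Lambda},\qquad\|u\|^2=|\Lambda|^{-1}\sum_\Lambda\|u_\Lambda\|^2 .
\]
Hence $\lmax(\chi\circ H)\le\max_\Lambda\lmax(H_\Lambda)$.

The matrix $H-\chi\circ H$ has independent Gaussian entries with variances at most $CR^{-2}W^{-d}$. Partition the torus into boxes with sides between $W$ and $2W$. Each block row of $H-\chi\circ H$ then has at most $3^d$ nonzero blocks, and each block has dimension $\OO(W^d)$. The usual net argument bounds the probability that a given block has norm above $3^{-d}\e$ by $\exp((C-c\e^2R^2)W^d)$. Therefore
\[
\P(\lmax(H)\ge x)\le N\pi(x-\e)+CN\exp\big((C-c\e^2R^2)W^d\big).
\]
We let $W\to\infty$, then $R\to\infty$, and then $\e\to0$. This proves the upper bound in \eqref{eq:bandtail}.

\smallskip\noindent{\bf Step 3} (Lower tail). Let $x<x'<2$, and fix a large $R$. By Lemma~\ref{lem:box} and Proposition~\ref{prop:lower}, $\pi(x')\ge e^{-CK^{3/4}}$. By \eqref{eq:bessel}, $\lmax(H_\Lambda)$ is a $\sqrt{2/K}$-Lipschitz function of standard Gaussians. Gaussian concentration therefore gives first $\E\lmax(H_\Lambda)\ge x'-\oo(1)$, and then $1-\pi(x)\le e^{-cW^d}$. The first inequality in \eqref{eq:indep} now yields $W^{-d}\log\P(\lmax(H)<x)\to-\infty$.

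\smallskip
Since $\cI$ is strictly increasing on $(2,\infty)$, the three steps show that $\lmax(H)\to x_b$ in probability. The same holds for $\|H\|$, because $-H$ has the same law as $H$. For $b=0$, the large deviation principle follows from \eqref{eq:bandtail}, Step 3 and the convergence to $x_0=2$, since $\cI$ is continuous, strictly increasing and unbounded on $(2,\infty)$.
\end{proof}

\end{document}
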